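\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, hyperref, a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HMt}{\widetilde{\mathit{HM}}}

\begin{document}

\title{Monopole Floer homology and Riemannian metrics without monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a rational homology three-sphere is an $L$-space if and only if it admits a Riemannian metric for which, in every spin$^c$ structure, the unperturbed Seiberg-Witten equations have no irreducible solutions and the reducible one is non-degenerate. In particular, every $L$-space is a minimal $L$-space in the sense of Lin and Lipnowski. We first cancel the irreducible solutions by Morse theory, and then realize the cancelling perturbation as a limit of degenerating metrics.
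\end{abstract}

\maketitle

We determine which rational homology three-spheres carry a Riemannian metric without irreducible Seiberg-Witten monopoles. Call a metric on $Y$ \textit{minimal} for a spin$^c$ structure $\mathfrak s$ if the unperturbed equations in $\mathfrak s$ have no irreducible solution and the Dirac operator of the reducible solution is invertible. (The second condition makes the first one stable under small perturbations.) A minimal metric forces the Floer homology to be as small as possible, and this is how Floer homology constrains geometry. For instance, Lin \cite{Lin1} excludes irreducible solutions when the first eigenvalue $\lambda_1^*$ on coexact $1$-forms is large compared with the Ricci curvature, and so bounds $\lambda_1^*$ on manifolds which are not $L$-spaces. Our main result is the converse of this mechanism.

\begin{thm}\label{main}
A rational homology sphere is an $L$-space if and only if it admits a Riemannian metric which is minimal for all spin$^c$ structures.
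\end{thm}

Here $Y$ is an $L$-space if $\HMt(Y,\mathfrak s)\cong\Z$ for every $\mathfrak s$. Equivalently, the reduced monopole Floer homology vanishes over every field, or $\widehat{HF}(Y,\mathfrak s)\cong\Z$ for every $\mathfrak s$ (see \cite{LM}). Theorem \ref{main} characterizes these manifolds with no reference to a chain complex, to trajectories or to perturbations.

Lin and Lipnowski \cite{LL} call $Y$ a \textit{minimal $L$-space} if it has a metric without irreducible solutions. To our knowledge, the previous examples were the manifolds of positive scalar curvature and the flat Hantzsche-Wendt manifold (\cite{KM}), the Solv manifolds (\cite{Lin2}), and finitely many hyperbolic manifolds for which $\lambda_1^*>2$ has been checked by computer, starting with \cite{LL}. All of them come from Weitzenb\"ock formulas. (For Seifert spaces there are also results in which the Levi-Civita connection is replaced by another one, see \cite{MOY} and \cite{BH}.) The new examples include:
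\begin{itemize}
\item the branched double covers of all non-split alternating links (\cite{OS2}), among which are hyperbolic manifolds of arbitrarily large volume;
\item all sufficiently large surgeries on a knot with a positive lens space surgery (\cite{OS1}).
\end{itemize}
The conjectural relation between $L$-spaces and taut foliations (see \cite{KMOS}, \cite{BGW}) also becomes a geometric alternative: an irreducible rational homology sphere should carry either a coorientable taut foliation or a minimal metric.

If a metric is minimal for $\mathfrak s$, the only critical point is a non-degenerate reducible, so that $\HMt(Y,\mathfrak s)\cong\Z$ (\cite{KM}). Theorem \ref{main} is therefore a consequence of the following.

\begin{thm}\label{general}
Every rational homology sphere $Y$ admits a metric which is minimal for all the spin$^c$ structures with $\HMt(Y,\mathfrak s)\cong\Z$.
\end{thm}

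\vspace{0.5cm}
The proof has four parts. We cancel the irreducible solutions with a large perturbation of the Chern-Simons-Dirac functional, using Manolescu's finite-dimensional approximation \cite{Man} and the $s$-cobordism theorem (Proposition \ref{cancel}). We replace this perturbation by an average of terms supported on arcs (Proposition \ref{wires}). We imitate each term by changing the metric, and adding a scalar potential, near its arc (Proposition \ref{realize}). Finally we absorb the potential in the metric.

The third part is inspired by Camar-Eddine and Seppecher \cite{CS}, who obtain arbitrary non-local Dirichlet forms as limits of local ones. It uses non-linear versions of two devices from the theory of harmonic spinors, the attached spheres of B\"ar \cite{Bar} and the codimension two surgery of Ammann, Dahl and Humbert \cite{ADH}. The last part exploits a second order effect of the metric on the Dirac operator which appears in \cite{DLV}.

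\vspace{1cm}
\textit{Conventions. }Our signs are those of \cite{KM}. Fix a metric $g$ and a spin structure, with spinor bundle $S$ and quaternionic structure $\jmath$. Spin$^c$ structures have the form $S\otimes E$ for a line bundle $E$. Let $\mathcal S$ be the set of those $E$ for which $\HMt\cong\Z$; it is invariant under conjugation. A configuration $(B,\psi)$ consists of a connection on $E$, with curvature $iF$, and a spinor. We write $B=B_0+ib$ with $B_0$ flat, and $D_B=D_b=D+i\rho(b)$. Define the $1$-form $\xi=\xi(\psi)$ by $\langle\xi,b\rangle=\frac12\langle i\rho(b)\psi,\psi\rangle$, so that $|\xi|=\frac12|\psi|^2$. We denote by $\Pi$ the projection to coexact forms, and by $\|\cdot\|$ the $L^2$ norm.

Given a real function $m$, consider the equations
\begin{equation}\label{sw}
*F+t^2\xi(\psi)=0,\qquad (D_B+m)\psi=0
\end{equation}
in the unknowns $B$, $\psi\not\equiv0$ and $t\geq0$. The metric is minimal exactly when there are no solutions for $m=0$. The equations are invariant under the conformal change $(g,\psi,m)\mapsto(\Omega^2g,\Omega^{-1}\psi,\Omega^{-1}m)$. For any configuration we have
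\begin{equation}\label{weitz}
\|D_B\psi\|^2=\|\nabla_B\psi\|^2+\int\frac{\mathrm{scal}}4|\psi|^2-2\int\langle *F,\xi\rangle,
\end{equation}
and for a solution of (\ref{sw}), with $\Delta=d^*d$,
\begin{equation}\label{point}
\Delta|\psi|+\Big(\frac{\mathrm{scal}}4-m^2+\frac{t^2}2|\psi|^2\Big)|\psi|\leq0.
\end{equation}
Comparison with $Cr/(r^2-|x|^2)$ gives the \textit{interior bound} $t|\psi|\leq C/r$ at the center of any ball of radius $r$ on which the geometry and $m$ are bounded at scale $r$.

A \textit{perturbation} is a gauge invariant function $f$ on the $L^2_1$ configurations of all the bundles $E$. We write $(J,q)$ for its $L^2$ gradient. We will always have $J(B,0)=0$, and $t^{-1}q(B,t\psi)$ will extend continuously to $t=0$. We say that $f$ is \textit{good} if for $E\in\mathcal S$ the equations
\begin{equation}\label{pert}
*F+t^2\xi(\psi)+J(B,t\psi)=0,\qquad D_B\psi+t^{-1}q(B,t\psi)=0
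\end{equation}
have no solution with $\psi\not\equiv0$ and $t\geq0$. We write $f_n\to f$ if the two perturbing terms in (\ref{pert}) converge as distributions whenever $t_n\to t$ and $(b_n,\psi_n)\to(b,\psi)$ weakly in $L^2_1$.

\begin{lemma}\label{open}
Suppose that $f$ is good, that $f_n\to f$, and that for large $n$
\begin{equation}\label{tame}
\|q_n(B,\psi)\|\leq C\|\psi\|,\qquad \|J_n(B,\psi)\|\leq C+\tfrac14\|\xi(\psi)\|+\tfrac14\|F\|.
\end{equation}
Then $f_n$ is good for large $n$.
\end{lemma}
\begin{proof}
Take solutions with $\|\psi\|=1$, and put $\xi=\xi(t\psi)$. The curvature equation and (\ref{tame}) give $\|J_n\|\leq C+\frac23\|\xi\|$. Then (\ref{weitz}), applied to $t\psi$, bounds $\|\xi\|$, and hence $t$ and $\|F\|$. In Coulomb gauge $b$ and $\psi$ are therefore bounded in $L^2_1$, and a weak limit solves (\ref{pert}).
\end{proof}

\vspace{1cm}
\textit{Cancelling the irreducible solutions. }Put $Q_0=\|\psi\|^2$. An \textit{observable} is a function which on each $E$ is given, in Coulomb gauge, by $\langle N_E\psi,\psi\rangle_{L^2}$ for a hermitian operator $N_E$ with smooth kernel.

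\begin{prop}\label{cancel}
There is a good perturbation, invariant under conjugation, of the form $\varphi(Q_0,Q_1,\dots,Q_r)$, where $Q_1,\dots,Q_r$ are observables and $\varphi$ is smooth and compactly supported.
\end{prop}

Fix $E\in\mathcal S$ and work on the slice $d^*b=0$. The remaining symmetry group $G$ is $\mathrm{Pin}(2)$ if $E$ is self-conjugate, and $S^1$ otherwise. Let $\omega_j$ be an orthonormal basis of coexact forms with $*d\omega_j=\lambda_j\omega_j$, ordered by $|\lambda_j|$, and put $\xi_j=\langle\xi,\omega_j\rangle_{L^2}$. We first show that finitely many modes of the curvature equation suffice for compactness.

\begin{lemma}\label{modes}
There are $n_0$, $\delta>0$ and $R_0\geq2/\delta$ with the following property. Suppose that $0\leq\nu_j\leq1$ for all $j$, that $\nu_j=1$ for $j\leq n_0$, and that
\[
\Big\|*db+\sum\nu_j\xi_j\omega_j\Big\|\leq1,\qquad\|D_b\psi\|\leq\delta\|\psi\|.
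\]
Then $\|\psi\|<R_0$.
\end{lemma}
\begin{proof}
The Kato and Sobolev inequalities give $\|\xi\|\leq\frac14\|\nabla_b\psi\|^2+C\|\psi\|^2$, so by (\ref{weitz})
\[
\|\nabla_b\psi\|^2+\sum_{j\leq n_0}\xi_j^2\leq C\|\psi\|^2.
\]
Thus $\xi/\|\psi\|^2$ is bounded in $L^{3/2}_1$, and it has $L^1$ norm $1/2$. Its divergence has $L^1$ norm at most $\delta$, because $|d^*\xi|\leq|D_b\psi||\psi|$. If the lemma failed with $n_0,R_0\to\infty$ and $\delta\to0$, these forms would subconverge in $L^1$ to a non-zero coclosed form orthogonal to all the $\omega_j$. This contradicts $b_1(Y)=0$.
\end{proof}

Define
\[
y(\psi)=-\sum_{j\leq n_0}\frac{\xi_j}{\lambda_j}\omega_j,\qquad \mathcal Q(\psi)=-\frac12\sum_{j\leq n_0}\frac{\xi_j^2}{\lambda_j},\qquad\Lambda(\psi)=\frac12\langle D\psi,\psi\rangle+\mathcal Q(\psi).
\]
Then $\nabla\Lambda=D_{y(\psi)}\psi$, which has norm at least $\delta\|\psi\|\geq2$ when $\|\psi\|\geq R_0$. Let $P_\lambda$ be the projection to the span $V_\lambda$ of the eigenspinors of $D$ with eigenvalue in $[-\lambda,\lambda]$.

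\begin{lemma}\label{conley}
There is $A>0$ such that, for every $R\geq R_0+6A$ and all large $\lambda$, the restriction of $\Lambda$ to the ball of radius $R+2$ in $V_\lambda$ has the following properties. Its gradient has norm at least $1$ where $\|z\|\geq R_0$, its critical values lie in $(-A,A)$, and the Conley index of its maximal invariant set has the integral homology of a sphere.
\end{lemma}
\begin{proof}
If $\|P_\lambda\nabla\Lambda(z)\|\leq1$ then $z$ is bounded in $L^2_1$, so that $(1-P_\lambda)\nabla\Lambda(z)$ is small. This gives the first property. At a critical point $\|z\|<R_0$, so $Dz$ is bounded independently of $R$ and $\lambda$; this gives the second. A trajectory which stays in the ball now loses energy at most $2A$, so it has length at most $2A$ outside the ball of radius $R_0$. It therefore stays within radius $R_0+2A$, and by bootstrapping it is bounded in every $L^2_k$, uniformly in $\lambda$.

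Recall from \cite{Man} that the Seiberg-Witten flow on the slice, projected to a large spectral subspace, has a large $L^2_k$ ball as an isolating neighborhood. The reduced homology of the Conley index is $\HMt(Y,\mathfrak s)$ up to a shift (\cite[Corollary 1.2.2]{LM}). The isolation is deduced from the fact that the bounded trajectories of the exact flow lie in a fixed ball. By continuation, it is enough to deform the non-linear term, keeping this property uniformly, until the flow is the product of a hyperbolic linear flow and the gradient flow of $\Lambda$. We do this in two stages.

Let $\pi$ be the projection to the span of $\omega_1,\dots,\omega_{n_0}$. For $s\in[0,1]$ and $a$ coexact put $\pi_s=\pi+s(\Pi-\pi)$ and $b=\pi_sa$, and consider
\[
\dot a=-*da-\pi_s\xi,\qquad\dot\psi=-D_b\psi-i\phi\psi,\qquad d\phi=s^2(1-\Pi)\xi,\quad\int\phi=0.
\]
For $s=1$ this is the Seiberg-Witten flow. The function $\mathcal L_s=\frac12\langle a,*da\rangle+\frac12\langle D_b\psi,\psi\rangle$ decreases at the rate $\|\nabla\mathcal L_s\|^2+s^2\|(1-\Pi)\xi\|^2$. By Lemma \ref{modes}, $\|\nabla\mathcal L_s\|\geq1$ when $\|\psi\|\geq R_0$. Moreover
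\[
\dot b-d\phi+*db=-s^2\xi-(1-s^2)\pi\xi.
\]
So along a trajectory on which $\|\psi\|$ is bounded, the Weitzenb\"ock formula on $\R\times Y$ gives $\Delta|\psi|^2\leq C|\psi|^2$. Hence $\psi$ is bounded pointwise, and the usual bootstrap bounds all derivatives of $(a,\psi)$. Applied to constant trajectories, this bounds the critical values of $\mathcal L_s$. As $|\frac d{dt}\|\psi\||\leq\|\nabla\mathcal L_s\|$, the length argument above then bounds $\|\psi\|$ uniformly on all bounded trajectories.

For $s=0$ we have the gradient flow of $\mathcal L_0$, which is the member $s'=1$ of the family
\[
\Lambda(\psi)+\tfrac12\langle a-s'y(\psi),*d(a-s'y(\psi))\rangle,\qquad s'\in[0,1].
\]
The two components of the gradient satisfy $\nabla_\psi=\nabla\Lambda+O(\|\nabla_a\|\|\psi\|)$. So the gradient is bounded below when $\|\psi\|\geq R_0$, and the critical values are those of $\Lambda$. The length argument bounds $\|\psi\|$, and hence $y(\psi)$, and the remaining estimates are linear. At $s'=0$ we have the desired product.
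\end{proof}

By a \textit{representation} we mean a sum of copies of $\mathbb C$ if $G=S^1$, and of $\HH$ if $G=\mathrm{Pin}(2)$. The action is free away from the origin.

\begin{lemma}\label{smale}
In the situation of Lemma \ref{conley}, there are representations $V_\pm$ and an invariant, compactly supported function $\Theta$ on $\{\|z\|<R\}\times V_+\times V_-$, with $|\Theta|\leq2A$ and $\Theta(0)=0$, such that
\[
\Lambda(z)+|w_+|^2-|w_-|^2+\Theta(z,w_+,w_-)
\]
has only one critical point, the origin, which is non-degenerate.
\end{lemma}
\begin{proof}
Take $\dim V_-\geq4$ and $\dim V_+$ much larger than $\dim V_\lambda+\dim V_-$, and let $\Lambda'=\Lambda+|w_+|^2-|w_-|^2$. The manifold $Z=\{\Lambda'=-A,\ \|z\|<R_0+3A\}$ is simply connected, because after removing the submanifolds $w_\pm=0$ it is homotopy equivalent to $S(V_+)\times S(V_-)$. The points of $\{\Lambda'=-A\}$ whose upward trajectory never reaches the level $A$ form a compact subset of $Z\cap\{w_+=0\}$. Enclose them in a non-empty compact invariant submanifold of $Z\cap\{w_+=0\}$. Make this simply connected by attaching cells $G\times D^1$ and $G\times D^2$, embedded in $Z$ by general position, and let $W_-\subset Z$ be an invariant regular neighborhood of the result.

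Let $W$ be the set of points of $\{|\Lambda'|\leq A\}$ whose downward trajectory either meets $W_-$ or never reaches the level $-A$. By the length argument, this is a compact cobordism contained in $\|z\|\leq R_0+5A$. It goes from $W_-$ to some $W_+$, is a product along its side, and contains all the critical points. The flow retracts $W\setminus\{w_\pm=0\}$ to $W_\pm\setminus\{w_\pm=0\}$, so $W$ and $W_+$ are simply connected too. As $(W,W_-)$ is an index pair, $H_*(W,W_-)$ is a single $\Z$, in a degree $n$ with $\dim V_-\leq n\leq\dim V_\lambda+\dim V_-$.

It follows that $H^*_{S^1}(W,W_-)$ is free over $\Z[U]$ on a generator $e$ of degree $n$. Restriction to the origin is an isomorphism in large degrees, so $n$ is even and $e$ restricts to $\pm U^{n/2}$. If $G=\mathrm{Pin}(2)$, then $\jmath^*U=-U$, so $\jmath^*e=(-1)^{n/2}e$. The Lefschetz number of $\jmath$ is $1$, and hence $4$ divides $n$. In both cases there is a representation $V'$ of dimension $n$.

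The space of paths in $W$ from $0$ to $W_-$ is an $(n-2)$-connected $G$-space, and $S(V')/G$ has dimension $n-2$. So there is an equivariant map $(D(V'),S(V'))\to(W,W_-)$. It pulls back $e$ to the Thom class up to sign, as one sees by restricting to the origin. It is therefore an isomorphism in homology. By general position we may take it to be an embedding, linear near the origin.

A collar of $W_-$ together with a neighborhood of this disk is an elementary cobordism, with one non-degenerate critical point at the origin. The rest of $W$ is a simply connected $h$-cobordism with a free $G$-action. Its quotient has fundamental group $1$ or $\Z/2$, whose Whitehead group vanishes. So it is a product relative to its side, by the $s$-cobordism theorem (\cite{Mil}). We obtain an invariant function $W\to[-A,A]$, equal to $\Lambda'$ near $\partial W$, whose only critical point is the origin, with value $0$. Let $\Theta$ be its difference with $\Lambda'$.
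\end{proof}

\begin{proof}[Proof of Proposition \ref{cancel}]
Fix $R=R_0+6A$ and write $z=P_\lambda\psi$. Realize $V_\pm$ as spans of further eigenspinors, with coordinates $w=(w_+,w_-)$ in which $\frac12\langle D\cdot,\cdot\rangle$ is $|w_+|^2-|w_-|^2$. Take their eigenvalues so large that $w$ has $L^2$ norm at most $1/\lambda$ on the support of $\Theta$. Put
\[
f_1=\beta(\|\psi\|)\big(\mathcal Q(z)-\mathcal Q(\psi)+\Theta(z,w)\big),
\]
where $\beta$ is a cutoff equal to $1$ on $[0,R+1]$ and to $0$ on $[R+2,\infty)$. A critical point of $\Lambda+f_1$ has $\|\psi\|\leq R+2$. Since $|\Theta|\leq2A$, it also has $\|\psi-z\|\leq C/\lambda$ with $C$ independent of $\lambda$. If $\|\psi\|\geq R+1$, then $\Theta$ vanishes nearby, $\psi$ is bounded in $L^2_1$, and $\nabla f_1$ is small; this contradicts $\|\nabla\Lambda\|\geq2$. On $\|\psi\|<R+1$ our function is that of Lemma \ref{smale} plus a non-degenerate quadratic form in the other variables. So for a large $\lambda$, which we now fix, the origin is the only critical point of $\Lambda+f_1$, and it is non-degenerate.

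Next we switch off the modes $n_0<j\leq l$ of the connection. Let $\sigma$ be a bounded function with $0\leq\sigma'\leq1$, equal to the identity on a long interval $[0,C_1]$, and put
\[
f_2=\frac12\beta(\|\psi\|^2/R')\sum_{n_0<j\leq l}\frac{\sigma(\xi_j^2)}{\lambda_j},
\]
with $R'$ very large compared with $l$ and $\sup|\sigma|$. For $f_1+f_2$, and with $t$ absorbed in $\psi$, the equations on the slice reduce to
\[
D_{b'}\psi+\nabla f_1=o(1)\psi,\qquad *db'=-\sum\nu_j\xi_j\omega_j.
\]
Here $\nu_j=1-\beta\sigma'$ for $n_0<j\leq l$, and $\nu_j=1$ otherwise. Lemma \ref{modes} gives $\|\psi\|\leq R+2$. Then (\ref{weitz}) gives $\|\nabla_{b'}\psi\|\leq C\|\psi\|$, so $\|\xi\|^2$ is bounded by a constant independent of $l$ and $\sigma$, which we take as $C_1$. Thus $\nu_j=0$ for $n_0<j\leq l$. As $l\to\infty$, solutions would converge to a non-zero critical point of $\Lambda+f_1$ or, after normalization, to a null vector of its Hessian at the origin. So (\ref{pert}) has no solutions for large $l$.

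The same compactness argument allows us to replace each $\xi_j(\psi)$ in $f_1+f_2$ by $\xi_j(P_{\lambda'}\psi)$, for $\lambda'$ large. We get an invariant function of $Q_0$ and $P_{\lambda'}\psi$, which vanishes when $P_{\lambda'}\psi=0$ or $Q_0$ is large. Smooth invariants of a compact linear group are smooth functions of the generating invariant polynomials (\cite{Sch}), so it has the required form. We make conjugate choices on conjugate bundles, extend the observables by zero to the other bundles, and sum over $\mathcal S$.
\end{proof}

\vspace{1cm}
\textit{Perturbations supported on arcs. }Identify $\HH$ with $\mathbb C^2$. A \textit{wire} is a Lipschitz path $\gamma:[0,1]\to Y$ with marked points $p_j=\gamma(s_j)$, where $0=s_1<\dots<s_k=1$, together with complex linear maps $U_j:S_{p_j}\to\HH$ commuting with $\jmath$ and a sign $\kappa=\pm1$. It defines
\[
\ell(B,\psi)=\sum_j(U_j\otimes\hol_j)\psi(p_j)\in\HH\otimes E_{p_1},
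\]
where $\hol_j$ is the parallel transport of $B$ from $p_j$ to $p_1$ along $\gamma$.

A finite measure on wires is \textit{diffuse} if $k$ and the $s_j$ are fixed, the Lipschitz constants and the $U_j$ are bounded, and the law of $\gamma(s)$ has a density bounded uniformly in $s$. Then $\ell$ is defined almost everywhere for $L^2_1$ configurations. Sums of diffuse measures are diffuse, after reparametrizing and adding marked points with $U_j=0$. By volume comparison, the minimizing geodesic between two independent points with bounded densities is diffuse. Such geodesics let us join independent diffuse wires. Traversed in both directions, they also let us insert an independent diffuse loop in a wire, which multiplies the holonomy by that of the loop.

The geometric construction below will produce isometries $T_j$ of $\HH$, commuting with $i$ and $\jmath$, which depend only on $k$, $j$ and $\kappa$. A wire is \textit{framed} if it is a smooth embedded arc with a spin frame $e(s):S_{\gamma(s)}\to\HH$, whose third vector is the unit tangent, such that $U_j=c_jT_je(s_j)$ with $c_j>0$. Finally, let
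\[
h(v)=\max_{a\in\HH}\Big(\re\langle a,v\rangle-\pi^2|a|^2-\frac{\pi^2}8|a|^4\Big),
\]
so that $a=\nabla h(v)$ is the solution of $2\pi^2(1+\frac14|a|^2)a=v$.

\begin{prop}\label{wires}
There is a diffuse measure $\mu$, supported on finitely many compact smooth families of framed wires, such that $f_\mu=\int\kappa\,h(\ell)\,d\mu$ is good. The same holds for every measure $\mu'\leq\mu$ for which $\mu-\mu'$ has small enough mass.
\end{prop}
\begin{proof}
We modify the perturbation of Proposition \ref{cancel} in five steps, keeping it good. The parameters of each step are fixed before the next one.

\textit{Step 1.} Write it as $\varphi(Q_0,Q^+,Q^-)$, where the observables $Q^+$ are even under conjugation, the observables $Q^-$ are odd, and $\varphi$ is even in the vector $Q^-$. Cutting off the dependence on $Q^-$ where $Q_0\leq\varepsilon$ changes $q$ by $O(\varepsilon\|\psi\|)$ and $J$ by $O(\varepsilon)$. So we may assume that $\varphi$ does not depend on $Q^-$ when $Q_0$ is small.

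Wires only produce even functions, so we store the value of $Q^-$ in the connection. Choose $1$-forms $\alpha_j,\alpha_j'$ of pointwise norm at most $\varepsilon$, one pair for each component of $Q^-$, with
\[
\int\alpha_j\wedge d\alpha_l'=\delta_{jl},\qquad\int\alpha_j\wedge d\alpha_l=\int\alpha'_j\wedge d\alpha'_l=0.
\]
Sums and differences of disjointly supported forms $n^{-1/2}\phi(x)(\cos nx_3\,dx_1\pm\sin nx_3\,dx_2)$ will do. Put $u_j=\int\alpha_j\wedge F$ and $v_j=\int\alpha_j'\wedge F$, let $\sigma(u)=\sin(\varepsilon u)/\varepsilon$ componentwise, and consider
\[
f=\varphi(Q_0,Q^+,\sigma(u))-\beta(Q_0)\,\sigma(v)\cdot Q^-.
\]
Here $\beta$ has compact support and equals $1$ near the support of $\varphi$. The derivatives $\partial_uf$ and $\partial_vf$ are bounded independently of $\varepsilon$. A solution on the slice therefore has $b=b'+b''$ with $*db'=-\Pi\xi$ and $\|b''\|_{L^3}\leq C\varepsilon$, and it satisfies
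\[
u_j=-\partial_{v_j}f-\langle\Pi\alpha_j,\xi\rangle,\qquad v_j=-\partial_{u_j}f-\langle\Pi\alpha'_j,\xi\rangle.
\]
The last terms are $O(\varepsilon\|\psi\|\|\psi\|_{L^6})$. Hence $\|D_{b'}\psi\|\leq C\|\psi\|+C\varepsilon\|\psi\|_{L^6}$, and (\ref{weitz}) for $b'$ gives uniform bounds. In the limit $\varepsilon\to0$ we find $u=\beta Q^-$ and $v=-\partial\varphi/\partial Q^-$, and we recover the original equations. So $f$ is good for small $\varepsilon$. By \cite{Sch}, $f$ is a smooth compactly supported function of $Q_0$ and of finitely many functions
\begin{equation}\label{three}
Q_0\cos\theta,\qquad Q^+_j,\qquad Q^-_j\sin\theta,\qquad\text{where }\theta=\int\alpha\wedge F.
\end{equation}

\textit{Step 2.} We approximate the functions (\ref{three}) by differences of functions $\int|\ell|^2d\mu$ with $\mu$ diffuse. Let $\gamma$ be the minimizing geodesic from $x$ to $y$, and let $\chi_E$ be the holonomy character of $B_0$. By Fourier analysis on $H_1(Y;\Z)$, the kernel of an observable is
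\[
\sum_{c\in H_1(Y;\Z)}\chi_E(c)\,N_c(x,y)\otimes\hol_\gamma(B_0),
\]
with $N_c(x,y):S_x\to S_y$ bounded and independent of $E$. For an even observable $N_c$ commutes with $\jmath$, and for an odd one $iN_c$ does. We absorb $\chi_E(c)$ by inserting in $\gamma$ a diffuse loop of class $c$. In Coulomb gauge $\hol_\gamma(B_0)=\hol_\gamma(B)\exp(i\int_\gamma b)$. Replace $b$ in this exponent by its projection to the first $n$ forms $\omega_j$. The resulting perturbations converge as $n\to\infty$, with $\|J\|$ bounded, so Lemma \ref{open} applies. As $Q^-\sin\theta=\re(-ie^{i\theta}Q^-)$, each function in (\ref{three}) has now been replaced by one of the form
\[
\int\re\Big(e^{i\int\alpha_\gamma\wedge F}\big\langle(N\otimes\hol_\gamma(B))\psi(x),\psi(y)\big\rangle\Big)d\mu.
\]
Here $N$ commutes with $\jmath$, and $\alpha_\gamma$ lies in a bounded subset of a finite-dimensional space of smooth forms.

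It remains to express the exponential through holonomies. By a partition of unity we may suppose that $\alpha=c\,\phi\,dx_3$ in a chart, where $\phi$ is a smooth probability density and $c$ is bounded. Let $\square_x$ be the square at $x$, parallel to the $x_1x_2$ plane, of signed area $-c/n$, and put
\[
W_n=\Big(\int\phi(x)\,\hol_{\partial\square_x}(B)\,dx\Big)^n.
\]
This is an average of products of $n$ holonomies. We have $|W_n|\leq1$, and $W_n\to\exp(i\int\alpha\wedge F)$ uniformly for $\|F\|$ bounded. In its derivative in a direction $\dot b$, the factor $-in\int\phi\,\hol_{\partial\square_x}\oint_{\partial\square_x}\dot b$ appears. With the holonomy replaced by $1$, this is bounded by $C\|\dot b\|$ after integrating by parts, and it tends to $i\int\alpha\wedge d\dot b$. The error in the replacement is at most $Cn^{-1/2}\|F\|\|\dot b\|$. So Lemma \ref{open} allows us to use $W_n$ in place of the exponential.

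After inserting the loops and polarizing, we have a good perturbation $\varphi(O_0,\dots,O_r)$, where $\varphi$ has compact support, $O_0=Q_0$, and $O_j=\int|\ell|^2d\mu_j$. The wires of $\mu_j$ have two effective marked points $x,y$. Either these are independent, or $x=y$ and $\int_\gamma\dot b$ is independent of $x$. In both cases
\begin{equation}\label{star}
\int\big|\partial_{\dot b}|\ell|^2\big|\,d\mu_j\leq C\|\psi\|^2\|\dot b\|.
\end{equation}

\textit{Step 3.} Approximate $e^{O_0}\varphi$ in $C^1$ by polynomials in the variables $e^{-O_j}\in[0,1]$. By Lemma \ref{open} we get a good linear combination of functions $e^{-O}$, where $O=\EE|\ell|^2$ for a diffuse probability measure, and $O$ contains $Q_0$ as a summand. Let $\mathcal B(v)=1-|v|^2/8+\cdots$ be the average of $\cos\re\langle u,v\rangle$ over the unit vectors $u\in\HH$. Then
\[
O^{(n)}=\big(\EE\,\mathcal B(\sqrt{8/n}\,\ell)\big)^n\longrightarrow e^{-O}.
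\]
Its gradient satisfies $\|q\|\leq C\|\psi\|$ and, by (\ref{star}), $\|J\|\leq C|\EE\mathcal B|^{n-1}\|\psi\|^2$. We claim that for every $\varepsilon>0$ the latter is at most $C_\varepsilon+C\varepsilon\|\xi\|$ when $n$ is large. This is clear if $\|\psi\|^2\leq\varepsilon\|\xi\|$. Otherwise $|\psi|\geq c\|\psi\|$ on a set of volume at least $c\varepsilon^2$. Then $|\EE\mathcal B|\leq1-c_\varepsilon\min(1,\|\psi\|^2/n)$, and the claim follows. So Lemma \ref{open} applies.

For independent uniform elements $u_1,\dots,u_n\in SU(2)$ we have $\EE\,\mathcal B(\sum u_jv_j)=\prod\mathcal B(v_j)$. Joining $n$ independent wires, rotated by the $u_j$, we see that $O^{(n)}$ is itself of the form $\EE\,\mathcal B(\ell)$. Hence there is a good perturbation $\int\kappa\,\mathcal B(\ell)\,d\mu$ with $\mu$ diffuse.

\textit{Step 4.} We have $\nabla\mathcal B(v)=\vartheta_0(|v|^2)v$ with $\vartheta_0\in C_0[0,\infty)$. Up to scaling, $\nabla h(v)=\vartheta(|v|^2)v$, where $\vartheta(x)+x\vartheta(x)^3=1$. The dilates of $\vartheta$ span a dense subspace of $C_0[0,\infty)$. Indeed, a finite measure which annihilates them has no atom at $0$, and in the variable $\log x$ it annihilates the translates of $x\vartheta'(x)$. The Fourier transform of this function is
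\[
-\int_0^1\big((1-\vartheta)\vartheta^{-3}\big)^{is}d\vartheta=-\mathrm{Beta}(1+is,1-3is),
\]
which never vanishes, so the measure is zero. We can therefore replace $\mathcal B$ by a linear combination of dilates of $h$, changing its gradient by at most $\varepsilon|v|$. This changes $q$ by $O(\varepsilon\|\psi\|)$ and $J$ by $O(\varepsilon\|\xi\|)$. So some $f_\mu$ with $\mu$ diffuse is good.

\textit{Step 5.} As $|\nabla h(v)|\leq C\min(|v|,|v|^{1/3})$, the bounds (\ref{tame}) hold uniformly for uniformly diffuse measures. If such measures converge weakly, for the uniform topology on paths, then the perturbations converge. Indeed, this is clear on smooth configurations, and the perturbing terms, paired with a smooth section, are equicontinuous in $(b,\psi)\in L^4$. This proves the last assertion of the proposition.

Partition the support of $\mu$ into finitely many sets of diameter at most $\varepsilon$. Move the mass of each set to one framed wire within distance $2\varepsilon$, keeping the Lipschitz constants bounded. This is possible because a non-zero $U_j$ determines $c_j$ and $e(s_j)$, so we only have to prescribe a frame at each marked point. Now spread each mass uniformly over the images of its wire under the diffeomorphisms $\exp(\sum v_lX_l)$ with $|v|\leq\varepsilon$, where $X_1,X_2,X_3$ is a global frame. These measures are uniformly diffuse and tend to $\mu$ as $\varepsilon\to0$.
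\end{proof}

\vspace{1cm}
\textit{The construction of the metrics. }We now come to the main step.

\begin{prop}\label{realize}
There are a metric and a smooth function $m$ on $Y$ for which (\ref{sw}) has no solutions with $E\in\mathcal S$.
\end{prop}

Along each of many wires we attach a tiny round sphere, joined to $Y$ at all the marked points. The potential $m$ puts the Killing spinors of the sphere close to resonance, and their non-linear response is the function $h$. The handles so created are removed by very thin surgeries.

Let $\eta\to0$ be a scale, and put $\tau=\eta^{1/2}$ and $L=|\log\eta|$. From now on, constants and $o(1)$ terms are uniform in $\eta$ and in the wire, unless we say otherwise.

\begin{lemma}\label{sample}
There are $c>0$ and, for a sequence $\eta\to0$, finite sets of disjoint wires in the support of $\mu$ with the following properties, where $\varrho=c\eta$.
\begin{enumerate}
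\item[(a)] The measures $\eta^2\sum\delta_\gamma$ converge to a measure $\mu'\leq\mu$ for which $f_{\mu'}$ is good.
\item[(b)] Distinct marked points are at distance at least $\eta^{3/4}$, and the ball of radius $20\varrho$ about a marked point meets no other wire.
\item[(c)] A ball of radius $r\geq\eta$ meets at most $C(r^2\eta^{-2}+L)$ wires, and contains at most $C(r^3\eta^{-2}+L)$ marked points. A ball of radius $\eta$ meets $o(L)$ wires.
\item[(d)] $\eta^4\sum_{\gamma\neq\gamma'}\int_{\gamma'}\mathrm{dist}(\cdot,\gamma)^{-3/2}\leq C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Sample $\lfloor|\mu|\eta^{-2}\rfloor$ wires independently. By diffuseness, a wire meets a given ball of radius $r$ with probability $O(r^2)$, and has a marked point in it with probability $O(r^3)$. In particular the wires are almost surely disjoint. A binomial variable with mean $M$ is at least $n$ with probability at most $(eM/n)^n$. A union bound over polynomially many balls then gives (c) with high probability, with $CL/\log L$ in the last statement. The sum in (d) has bounded expectation. The expected fraction of wires which violate (b) is $O(c^2)+o(1)$, and we discard them. For $c$ small, (a) follows along a subsequence from the law of large numbers and Proposition \ref{wires}.
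\end{proof}

The frame of a wire gives Fermi coordinates about a slight extension of it. In them, $g$ differs from the flat metric by $O(r)$, where $r$ is the distance from the axis. We make the metric flat on the balls $B(p_j,9\varrho)$ and on very thin disjoint tubes about the wires, using cutoffs with gradient $O(1/r)$. The new metrics $g_\eta$ have bounded first derivatives, and $g_\eta-g$ is $O(\eta)$ and supported in a set of volume $o(1)$. Near $p_j$ we use the flat coordinate $x$ centered at $p_j$, and $\theta$ denotes the angle about the axis.

Choose points $x_k,\dots,x_1$, in this order, on a short oriented arc of a great circle in the unit sphere $S^3$. Let $\pi_j:S^3\setminus x_j\to\R^3$ be an orientation preserving stereographic projection, followed by a dilation. We require that it take the great circle to the oriented third axis, and preserve the angle $\theta$. For each wire take a copy of $S^3$, and glue it to $Y$ at each $p_j$ by the conformal map $x=c_j\tau^3\pi_j$, along the \textit{neck} $C_0\tau^3<|x|<8\varrho$. Here $C_0$ is a large constant, and we discard $|x|\leq C_0\tau^3$ from $Y$ and $|x|\geq8\varrho$ from $S^3$. The result is a conformal manifold $Y'$, the connected sum of $Y$ with $k-1$ copies of $S^1\times S^2$ for each wire.

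The segment from $p_j$ to $p_{j+1}$ and the arc from $x_{j+1}$ to $x_j$ close up to a knot $K_j$. Let $K$ be the union of all these knots. The M\"obius holonomy about $K_j$ sends the exterior of a small ball about $p_{j+1}$ into a small ball about $p_j$, and it preserves $\theta$. It is therefore conjugate to a dilation. So a neighborhood of $K_j$ is conformal to
\[
ds^2+\sin^2s\,d\theta^2+dz^2,\qquad s<r_0,
\]
with $z$ periodic. We replace it by a solid torus with metric
\begin{equation}\label{torus}
ds^2+w(s)^2d\theta^2+v(s)^2dz^2,\qquad -2\leq s<r_0.
\end{equation}
Here $w$ is non-decreasing, equal to $\varepsilon$ for $s\leq0$ and to $\sin s$ for $s\geq2\varepsilon$. The function $v$ is fixed, equals $1$ for $s\geq-1$, and closes the $z$ circles smoothly at $s=-2$. Call the result $Y_\varepsilon$.

The knot $K_{k-1}$ crosses the $k$th neck once, and no other knot crosses it, so the surgery on $K_{k-1}$ cancels that handle. Inductively, we have only replaced a ball about each wire by another ball. So $Y_\varepsilon\cong Y$, with an evident identification of spin and spin$^c$ structures. The $\theta$ circles are isotopic to small circles about the rest of the axis, so the spin structure extends over $K$ to $Y'$.

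For a wire of sign $\kappa$, identify with $\HH$ the space of Killing spinors on $S^3$ with $Da=-\frac32\kappa a$, using their constant pointwise norm. Let $\mathcal G(y)=-\rho(y)/4\pi|y|^3$ be the fundamental solution of the flat Dirac operator. In the flat metric near $p_j$, at $x=\eta y$, the spinor $\tau a$ becomes
\begin{equation}\label{tail}
\mathcal G(y)\,c_jT_j^*a+o(1)=\mathcal G(y)U_j^*a+o(1).
\end{equation}
This defines $T_j$, and we choose the dilation in $\pi_j$ so that $T_j$ is an isometry. In Fermi coordinates the construction depends continuously on a connected set of parameters, so $T_j$ depends only on $k$, $j$ and $\kappa$, as promised.

On each sphere, in the round metric, we set
\[
m=\kappa\big(\tfrac32-\tau^2\big).
\]
We cut this off in $6\varrho<|x|<7\varrho$, and put $m=0$ on the rest of $Y$. We also make $m$ vanish near $K$, by a change of $L^{10}$ norm at most $\tau^{10}$. We take $r_0$ so small that $m=0$ on the solid tori.

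\vspace{0.5cm}
Suppose that Proposition \ref{realize} is false. Then (\ref{sw}) has solutions on all the manifolds $Y_\varepsilon$, and we may assume that they belong to one $E\in\mathcal S$. We first let $\varepsilon\to0$.

\begin{lemma}\label{surgery}
For each small $\eta$ there is a solution $(B,\psi,t)$ of (\ref{sw}) on $Y'\setminus K$ with the following properties.
\begin{enumerate}
\item[(i)] $\psi\in L^p$ for $p<10/3$.
\item[(ii)] $B$ extends to a singular connection on $Y'$, for which $(D_B+m)\psi=0$ weakly. Its curvature is the measure $\F$ given by $*\F=-t^2\xi-\sum\Phi_jK_j$, where $K_j$ denotes the current of integration and the $\Phi_j$ are constants with $|\Phi_j|\leq C/L$.
\item[(iii)] The holonomy of $B$ along the parallel of $K_j$ with coordinates $(s,\theta)$ tends to $1$ as $s\to0$, in mean over $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Except in the bound for $\Phi_j$, constants in this proof may depend on $\eta$. On (\ref{torus}) trivialize $S$ by the coordinate frame, and let $\nabla$ be the derivative coupled to $B$ in this trivialization. The Dirac equation for $\tilde\psi=(vw)^{1/2}\psi$ is
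\[
\nabla_s\tilde\psi=w^{-1}A_\theta\tilde\psi+v^{-1}A_z\tilde\psi,\qquad A_\theta=\rho_s\rho_\theta\nabla_\theta,\quad A_z=\rho_s\rho_z\nabla_z.
\]
Let $\mathcal H$, $\mathcal E_\theta$ and $\mathcal E_z$ be the integrals of $|\psi|^2$, $\langle A_\theta\psi,\psi\rangle$ and $\langle A_z\psi,\psi\rangle$ over the level torus $\Sigma_s$. The anticommutator of $A_\theta$ and $A_z$, and their commutators with $\nabla_s$, are given by the three components of the curvature. The curvature equation then yields
\begin{align*}
\mathcal H'&=2w^{-1}\mathcal E_\theta+2v^{-1}\mathcal E_z,\\
\mathcal E_\theta'&=2\int_{\Sigma_s}w^{-1}|\nabla_\theta\psi|^2+t^2w(\xi_s^2+\xi_z^2),\\
\mathcal E_z'&=2\int_{\Sigma_s}v^{-1}|\nabla_z\psi|^2+t^2v(\xi_s^2+\xi_\theta^2).
\end{align*}
All three functions vanish at the core, so they are non-negative and non-decreasing.

Normalize $\psi$ to have $L^2$ norm $1$ outside $\{s<r_0/2\}$. Then $t$ is bounded, by the interior bound. Monotonicity bounds $\mathcal H$, $\mathcal E_\theta$ and $\mathcal E_z$ for $s\leq r_0/2$, and it gives
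\begin{equation}\label{log}
\mathcal E_\theta(r)\leq C/\log(r_0/r)\qquad\text{for }2\varepsilon\leq r\leq r_0/4.
\end{equation}
A subsequence therefore converges, smoothly on compact sets after gauge transformations, to a non-zero solution on $Y'\setminus K$.

The bounds on $\mathcal H$ and $\mathcal E_z$, with the Sobolev inequality in $z$, give on every slice
\begin{equation}\label{slice}
\int_{|s|<r,\ z=\mathrm{const}}|\psi|^2\leq Cr^{1/2}.
\end{equation}
In the limit $|\psi|$ is subharmonic near $K$ by (\ref{point}), so $|\psi|^2\leq Cs^{-3/2}$. Together with $\mathcal H\leq C$, this proves (i). By (\ref{slice}), the holonomy around the $\theta$ circles converges uniformly as $s\to0$. Its limit does not depend on $z$, because $t\xi_s\in L^2$ forces $t^2\int_{\Sigma_s}|\xi_s|\to0$ along a sequence. This gives the formula for $\F$, with $\Phi_j$ determined modulo $2\pi$. The Dirac equation holds across $K$ because $\psi/s\in L^1$.

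To estimate $\Phi_j$, consider any metric $g_\Sigma+w^2d\theta^2$, where $w$ is a function on a surface $\Sigma$. After dividing by $w^2$ it is a product, on which $D_B^2=-\nabla_\theta^2+D_\Sigma^2$ plus the mixed curvature terms. For $\zeta$ compactly supported in $\Sigma$, a solution of (\ref{sw}) thus satisfies
\[
2t^2\int\zeta^2w|\xi_\Sigma|^2\leq\int w\big(|d\zeta|^2+m^2\zeta^2\big)|\psi|^2,
\]
where $\xi_\Sigma$ is the part of $\xi$ tangent to $\Sigma$. Apply this to the part $\eta^{1.4}<|x|<\eta^{1.1}$ of the $j$th neck, with its cylindrical metric. It has length comparable to $L$, and on it $|m|\leq C\eta^{0.1}$. The function $w$ is the sine of the distance from the poles of $S^2$, and $t|\psi|\leq C/w$ with a universal constant. A logarithmic cutoff at the poles costs nothing, as $\mathcal H$ is bounded. With a cutoff of slope $C/L$ along the cylinder, the integral of $t^4w|\xi_\Sigma|^2$ over its middle half is at most $C/L$, because $1/w$ is integrable on $S^2$. By Cauchy-Schwarz, the flux of $t^2\xi$ through some cross-section is at most $C/L$. Up to sign and modulo $2\pi$ this flux is $\Phi_j-\Phi_{j-1}$, where $\Phi_0=\Phi_k=0$. This proves (ii).

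Fix a small $r$. On $s\leq-r$ the interior bound, applied after unwrapping $\theta$, shows that the flux through a slice $z=\mathrm{const}$ is $O(\varepsilon/r^2)$. By (\ref{slice}) and (ii), for small $\varepsilon$ the holonomy around all the $\theta$ circles in $s\leq r$ is close to $1$. In our frame spinors are antiperiodic in $\theta$, so $\nabla_\theta$ is uniformly invertible there. Hence $\int_{-2}^rw^{-1}\mathcal H\,ds\leq C\mathcal E_\theta(r)$. The left side controls the mean over $\theta$ of the absolute flux through the disk $\{s\leq r,\ \theta=\mathrm{const}\}$. So (iii) follows from (\ref{log}).
\end{proof}

\vspace{1cm}
\textit{The limit of many wires. }For a measure put $\|\F\|_*=\sup r^{-1}|\F|(B_r)$, the supremum being over all balls. Let $I$ be convolution with $\mathrm{dist}^{-2}$. Adams' inequality \cite{Ada} states that $\int_{B_r}(I|\F|)^q\leq C\|\F\|_*^qr^{3-q}$ for $q<2$. For a function $V$ with $\int_{B_r}|V|^q\leq r^{3-q}$, the Fefferman-Phong inequality (\cite{CF}, \cite{Ols}) states that $u\mapsto V\cdot Iu$ is bounded on $L^{p'}$ for $1<p'<q$. By duality,
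\begin{equation}\label{fp}
\big\|I(u\cdot I|\F|)\big\|_{L^p}\leq C_p\|\F\|_*\|u\|_{L^p},\qquad2<p<\infty.
\end{equation}

On a ball, the averaged Poincar\'e lemma gives a gauge with $|b|\leq CI|\F|$. Patching gives one on a spherical shell when $\|\F\|_*$ is small, and the Coulomb gauge is one on $S^3$ or $Y$. We always use such gauges. When $\|\F\|_*\to0$, any two of them differ on a rescaled ball or shell by a transformation which subconverges in measure to a constant.

\begin{lemma}\label{reg}
On a unit ball with metric $C^1$-close to the flat one, suppose that $\|\F\|_*$ is small and $|m|\leq1$. Then the weak solutions $\psi\in L^3$ of $(D_B+m)\psi=0$ with $\|\psi\|\leq1$ lie in a fixed compact subset of $L^6(B_{1/2})$.
\end{lemma}
\begin{proof}
Multiply $\psi$ by a cutoff and convolve the equation with $\mathcal G$. By (\ref{fp}) and the Calder\'on-Zygmund inequality, the terms coming from $b$ and from the principal part of the metric are small operators on both $L^3$ and $L^{12}$. The other terms map $L^3$ to $L^{12}$. So the interior $L^{12}$ norm is controlled by the $L^3$ norm. Applying this on all smaller balls and interpolating, it is controlled by the $L^2$ norm. Finally $D\psi$ is bounded in $L^{3/2}$, which gives compactness.
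\end{proof}

Let $Y^\circ=Y\setminus\bigcup B(p_j,\varrho)$. Choose a metric in the conformal class of $Y'$ which is $\eta^{-2}g_\eta$ on $Y^\circ$, cylindrical along the necks, and of uniformly bounded geometry in the $C^1$ sense.

\begin{lemma}\label{small}
In this metric, $\sup_{r\leq1}r^{-1}|\F|(B_r)\to0$ as $\eta\to0$.
\end{lemma}
\begin{proof}
The contribution of $K$ is $o(L)\cdot C/L$, by Lemmas \ref{sample}(c) and \ref{surgery}(ii). For fixed $\eta$, the quantity $r^{-1}\int_{B_r}t^2|\xi|$ tends to zero uniformly with $r$, by Lemma \ref{surgery}(i). If the lemma fails, choose the smallest radius at which some ball attains a fixed small value, and rescale that ball to unit size. By Lemma \ref{reg}, $t\psi$ converges to a non-zero solution of (\ref{sw}) with $t=1$. Conformally, it is defined on $\R^3$ or $S^2\times\R$ with $m=0$, or on $S^3\setminus\{x_1,\dots,x_k\}$ with $m=\pm\frac32$.

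The interior bound excludes $\R^3$. Together with (\ref{point}) it also excludes $S^2\times\R$. In the last case (\ref{point}) gives exponential decay at rate $2/3$ on the cylindrical ends. This means that $|\psi|\leq C\,\mathrm{dist}(\cdot,x_j)^{-1/3}$ in the round metric, so we may apply (\ref{weitz}) after cutting off at the punctures. As in Friedrich's estimate \cite{Fri}, the inequality $|\nabla_B\psi|^2\geq\frac13|D_B\psi|^2$ gives
\begin{equation}\label{fried}
\tfrac23m^2\|\psi\|^2\geq\tfrac32\|\psi\|^2+2\|\xi\|^2.
\end{equation}
Hence $\psi=0$, a contradiction.
\end{proof}

By unique continuation we can normalize $\psi$, rescaling $t$ accordingly, so that
\begin{equation}\label{norm}
\max_x\ \eta^{-3}\int_{B(x,\eta)\cap Y^\circ}|\psi|^2=1
\end{equation}
in the metric $g_\eta$. Lemma \ref{small} gives $t\eta\to0$. Let $\zeta$ be a radial cutoff on each neck, equal to $0$ for $|x|\leq4\varrho$ and to $1$ for $|x|\geq5\varrho$. The flux of $\F$ through a neck is a small multiple of $2\pi$, and so it is zero. On the $j$th neck this says that
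\begin{equation}\label{flux}
\Phi_j-\Phi_{j-1}=-t^2\int\langle\xi,d\zeta\rangle.
\end{equation}
In particular $|\Phi_j|\leq Ct^2\eta^2$. With Lemma \ref{reg} we get $\|\F\|_*\leq Ct^2\eta^2$ near the shell $2\varrho\leq|x|\leq7\varrho$. Multiplying $b$ by a cutoff in this shell preserves that bound.

\begin{lemma}\label{sphere}
For each wire there are a Killing spinor $a$ and bounded constant spinors $\psi_j$ such that $|a|\leq C(1+t)^{-2/3}$, $|\Phi_j|\leq C\eta^{1/3}$, and
\begin{gather}
\psi(\eta y)=\psi_j+\mathcal G(y)U_j^*a+o(1)\quad\text{near }p_j,\text{ in }L^6_{\mathrm{loc}}(\R^3\setminus0),\label{local}\\
-2\pi^2\kappa\big(1+\tfrac14t^2|a|^2\big)a=\sum U_j\psi_j+o(1),\label{response}\\
\Phi_j-\Phi_{j-1}=-t^2\eta^2\big(\re\langle iU_j^*a,\psi_j\rangle+o(1)\big).\label{current}
\end{gather}
The gauges in (\ref{local}) agree asymptotically with a single gauge on the sphere.
\end{lemma}
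\begin{proof}
Work in the round metric. Extend $B$ over $S^3$ by cutting off $b$ in $6\varrho<|x|<7\varrho$, and put it in Coulomb gauge. By Lemma \ref{small}, summed over dyadic shells, the curvature has $\|\cdot\|_*=o(1)$. So $\|b\|_{L^{9/5}}=o(1)$. The spinor $\chi=\tau^{-1}(1-\zeta)\psi$ satisfies
\begin{equation}\label{chi}
(D_b+m)\chi=\Gamma,\qquad\Gamma=-\tau^{-1}\rho(d\zeta)\psi.
\end{equation}
The source lies at distance about $\tau$ from the points $x_j$, and has $L^6$ mean $O(1/\tau)$ there. So $\|\Gamma\|_{L^1}\leq C\tau^2$ and $\|\Gamma\|_{L^{9/7}}\leq C\tau^{4/3}$. Write $\chi=a+\chi^\perp$, where $a$ is the projection to the kernel of $D+\frac32\kappa$. Inverting this operator on the complement, and absorbing $b\chi^\perp$ by (\ref{fp}), we obtain
\begin{equation}\label{perp}
\|\chi^\perp\|_{L^{9/4}}\leq C\tau^{4/3}+C\big(\|b\|_{L^{9/5}}+\tau^2\big)|a|.
\end{equation}
Put $M=|a|+(1+t)^{-2/3}$. As $t\tau^2\to0$, the right side of (\ref{perp}) is $o(M)$.

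In (\ref{flux}) we may replace $\zeta$ by a fixed cutoff about $x_j$. As $\xi(a)$ is coclosed, this gives $\Phi_j=o(t^2\tau^2M^2)$. Outside the shells, the curvature is $-t^2\tau^2*\xi(\chi)$ plus the terms on $K$. The part in the shells contributes $O(t^2\eta^2\tau^{2/3})=o(t^2\tau^2M^2)$ to $\|b\|_{L^{9/5}}$. Since $I$ maps $L^{9/8}$ to $L^{9/5}$, we conclude that
\[
b=b_a+o(t^2\tau^2M^2)\ \text{ in }L^{9/5},\qquad b_a=-t^2\tau^2(*d)^{-1}\xi(a).
\]
The form $\xi(a)$ is left or right invariant, so $*d\xi(a)=\pm2\xi(a)$. Therefore
\[
i\rho(b_a)a=-\tfrac14\kappa t^2\tau^2|a|^2a.
\]
The sign is forced by (\ref{fried}), because with the other sign a small $a$ would give a solution on $S^3$ with $|m|<\frac32$. Pairing (\ref{chi}) with a unit Killing spinor $a'$ now gives
\begin{equation}\label{pair}
-2\pi^2\kappa\big(1+\tfrac14t^2|a|^2\big)\langle a,a'\rangle=\tau^{-2}\int\langle\Gamma,a'\rangle+o(M+t^2M^3).
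\end{equation}
As $M+t^2M^3\leq C(1+|a|+t^2|a|^3)$, it follows that $|a|+t^2|a|^3\leq C$. This is the bound on $a$. It also gives
\begin{equation}\label{sharp}
\|\chi^\perp\|_{L^{9/4}}\leq C\tau^{4/3},\qquad|\Phi_j|+\|b\|_{L^{9/5}}\leq Ct^{2/3}\eta\leq C\eta^{1/3}.
\end{equation}

By (\ref{norm}), (\ref{sharp}) and Lemma \ref{reg}, $\psi(\eta y)$ subconverges to a harmonic spinor on $\R^3\setminus0$ which is bounded at infinity. By (\ref{tail}) and (\ref{sharp}), its difference with the limit of $\mathcal GU_j^*a$ is in $L^{9/4}$ near the origin. This difference is thus entire and bounded, hence constant, which proves (\ref{local}).

Now $\int\rho(d\zeta)\mathcal G\,dy=1$, and odd terms integrate to zero. By conformal invariance,
\[
\int\langle\Gamma,a'\rangle=\tau^{-2}\int\langle\psi,\rho(d\zeta)\tau a'\rangle\,dx=\tau^2\Big(\sum\langle\psi_j,U_j^*a'\rangle+o(1)\Big).
\]
So (\ref{pair}) gives (\ref{response}). Substituting (\ref{local}) in (\ref{flux}) gives (\ref{current}) in the same way.
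\end{proof}

\begin{proof}[Proof of Proposition \ref{realize}]
We show that our solutions converge to a solution of (\ref{pert}) for $f_{\mu'}$, which contradicts Lemma \ref{sample}(a). Work on $(Y,g_\eta)$. Put $\hat\psi=\zeta\psi$, and extend $B$ to a connection $\hat B$ on $E$ by cutting off $b$ in $2\varrho<|x|<3\varrho$. Then
\begin{equation}\label{outer}
D_{\hat B}\hat\psi=\hat\Gamma,\qquad *\hat\F=-t^2\xi(\hat\psi)-\sum\Phi_j\gamma_j+\hat e,
\end{equation}
where $\gamma_j$ is the segment from $p_j$ to $p_{j+1}$ and the sum is over all segments of all wires. The terms $\hat\Gamma=\rho(d\zeta)\psi-m\hat\psi$ and $\hat e$ are supported in the balls $B(p_j,7\varrho)$. In each ball their masses are $O(\eta^2)$ and $O(t^2\eta^3)$ respectively, and in the gauge of (\ref{local})
\begin{equation}\label{charge}
\int\hat\Gamma=\eta^2\big(U_j^*a+o(1)\big).
\end{equation}

\textit{A mean value estimate.} By Lemma \ref{reg}, $\hat\psi$ has bounded $L^6$ mean on every ball of radius $\eta$. Let $\bar\Phi$ be the largest of all the $|\Phi_j|$. By Lemma \ref{sample}(c),
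\[
|\hat\F|(B_r)\leq Ct^2r^3+C\bar\Phi Lr\qquad\text{for }r\geq\eta.
\]
Moreover $\bar\Phi L/\eta\leq Ct\bar\Phi^{1/2}L=o(t)$. Choose a gauge on a ball of radius $R_1/(1+t)$, or on all of $Y$ if $t$ is bounded. Summing over dyadic scales, the $L^{4/3}$ mean of $b$ on every ball of radius $\eta$ is at most $C(1+t)$, where $C$ depends on $R_1$.

Let $\bar\psi(x,r)$ be the mean of $\hat\psi$ against a radial bump of radius $r$, in normal coordinates at $x$. The derivative in $r$ of the bump is the divergence of a radial field $X$ of size $r^{-3}$. So $\partial_r\bar\psi=\pm\int\rho(X)D_0\hat\psi$, with $D_0$ the flat Dirac operator. The errors due to the metric are bounded after an integration by parts, and hence
\[
|\partial_r\bar\psi|\leq C(1+t)+Cr^{-3}\int_{B(x,r)}|\hat\Gamma|.
\]
For $r<\eta^{3/4}/4$ at most one marked point contributes, and for larger $r$ we use Lemma \ref{sample}(c). For $R\eta\leq r\leq c/(1+t)$ we obtain
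\begin{equation}\label{mean}
|\bar\psi(x,R\eta)-\bar\psi(x,r)|\leq C(1+t)r+CR^{-2}+o(1).
\end{equation}
At scale $\eta$ about any point $x$, the spinor $\psi$ is asymptotically constant or of the form (\ref{local}). We call the constant term $\psi_x$. Then $\bar\psi(x,R\eta)=\psi_x+O(R^{-2})+o(1)$.

\textit{The numbers $t$ are bounded.} Suppose that $t\to\infty$. Then $a\to0$ for all wires, so $\bar\Phi=o(t^2\eta^2)$ by (\ref{current}). At a point $x$ which realizes (\ref{norm}) we have $|\psi_x|\geq c_0>0$. Dilate the ball $B(x,R_1/(1+t))$ by the factor $1+t$. By Lemma \ref{sample}(b) and (c), and since $t\eta\to0$, the masses of $\hat\Gamma$, $\hat e$ and $\sum\Phi_j\gamma_j$ tend to zero after the dilation. The spinors are bounded in $L^6$ and $D\hat\psi$ is bounded in $L^1$, so they subconverge in $L^4_{\mathrm{loc}}$. The forms $b$ subconverge weakly in $L^{4/3}$.

The limit solves (\ref{sw}), with $t=1$ and $m=0$, on a flat ball of radius $R_1$. By the interior bound it has norm at most $C/R_1$ near the center, with $C$ universal. Choose $R_1$ so that this is less than $c_0/2$. Then (\ref{mean}), with $(1+t)r$ small and $R$ large, gives a contradiction.

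\textit{The limit.} We may now assume that $t$ converges. In the Coulomb gauge of $Y$, a subsequence has $\hat\psi\to\psi_\infty$ in $L^4$ and $b\to b_\infty$ in $L^{4/3}$. The right sides of (\ref{outer}) have weak limits in $L^\infty$, so $b_\infty$ and $\psi_\infty$ are continuous. By (\ref{mean}), $\psi_x=\psi_\infty(x)+o(1)$ uniformly in $x$. Therefore
\[
\psi_j=u_j\psi_\infty(p_j)+o(1),
\]
where the unitary map $u_j:E_{p_j}\to\mathbb C$ is the asymptotic transition from the gauge of $Y$ to that of the sphere. If $\psi_\infty$ were zero, (\ref{response}) would give $a\to0$, contradicting (\ref{norm}). So $\psi_\infty\not\equiv0$.

\textit{The phases.} Put $B_\infty=B_0+ib_\infty$. We claim that
\begin{equation}\label{phase}
u_{j+1}\circ\hol_{\gamma_j}(B_\infty)\circ u_j^{-1}\longrightarrow1
\end{equation}
in mean over the wires. Fix a small $\delta$. For $\nu\in[\delta/2,\delta]$, displace $K_j$ within a page $\theta=\mathrm{const}$ as follows. In Fermi coordinates, follow the rays from $p_j$ and $p_{j+1}$ which make the angle $\nu$ with $\gamma_j$, until they meet. On the sphere these rays continue as great circles from $x_j$ and $x_{j+1}$, and again we follow them until they meet. We compute the holonomy of this loop in two ways, in mean over $(\nu,\theta)$, using $\hat B$ on the side of $Y$.

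First use the two gauges. The displaced curves have density at most $C_\delta\,\mathrm{dist}^{-2}$, where the distance is from the points $x_j$ or $p_j$. On the sphere, the mean of $|\int b|$ is at most $C_\delta\|b\|_{L^{9/5}}\tau^{-2/3}=o(1)$, by (\ref{sharp}). On $Y$ we have $\int|b-b_\infty|\,\mathrm{dist}^{-2}=o(1)$ along the displaced curves, because $b\to b_\infty$ in $L^1$ and $b$ has bounded means at scale $\eta$. So the holonomy is the left side of (\ref{phase}), up to $o(1)$ and to an error which tends to zero with $\delta$.

Next use Stokes' theorem and Lemma \ref{surgery}(iii). In mean, the holonomy differs from $1$ by at most a constant times the integral of $1/r$ against the absolute curvature. Here $r$ is the distance from $K_j$, and the integral is over the swept region with $K_j$ removed. On the sphere this is $O(\eta)$, because $\tau^{-1}\psi$ has bounded $L^6$ means on dyadic shells, by (\ref{sharp}) and Lemma \ref{reg}. On $Y$, the terms $\xi(\hat\psi)$ and $\hat e$ contribute $O(\delta)+o(1)$. The other wires contribute at most
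\[
C\eta^2\delta^{1/2}\sum_{\gamma'\neq\gamma}\int_{\gamma'}\mathrm{dist}(\cdot,\gamma)^{-3/2},
\]
whose mean over $\gamma$ is $O(\delta^{1/2})$ by Lemma \ref{sample}(d). Letting $\delta\to0$ proves (\ref{phase}).

\textit{Conclusion.} By (\ref{phase}), $\sum U_j\psi_j=u_1\ell(B_\infty,\psi_\infty)+o(1)$ in mean. So (\ref{response}) says that $a=-\kappa\,t^{-1}\nabla h(tu_1\ell)+o(1)$. The spinor gradient of $\kappa h(\ell)$ at $(B_\infty,t\psi_\infty)$ is a sum of point masses $q_j\delta_{p_j}$, and we have shown that $U_j^*a=-u_jq_j/t+o(1)$ in mean. By (\ref{charge}) and Lemma \ref{sample}(a), $\hat\Gamma$ converges to the term $-t^{-1}q(B_\infty,t\psi_\infty)$ of $f_{\mu'}$.

The gradient of $\kappa h(\ell)$ in the connection is a combination $\sum J_j\gamma_j$. Gauge invariance determines its coefficients through $J_0=0$ and $J_j-J_{j-1}=\re\langle iq_j,t\psi_\infty(p_j)\rangle$. Comparing with (\ref{current}), we find $\Phi_j=\eta^2(J_j+o(1))$ in mean. So $\sum\Phi_j\gamma_j$ converges to the term $J(B_\infty,t\psi_\infty)$ of $f_{\mu'}$. Finally $\hat e$ has total mass $O(\eta)$, and $g_\eta\to g$ uniformly and in every $L^p_1$ with $p<\infty$. Thus (\ref{outer}) converges to (\ref{pert}), as claimed.
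\end{proof}

\vspace{1cm}
It remains to trade the potential for a change of metric.

\begin{proof}[Proof of Theorem \ref{general}]
Start from the pair $(g,m)$ of Proposition \ref{realize}. Write $m$ as a finite sum of terms $\pm\phi^2$, with each $\phi$ smooth and supported in a coordinate ball. We remove these terms one at a time. In the trivialization of $S$ given by a global orthonormal frame $e_j$,
\[
D_B=\sum\rho(e_j)\Big(\nabla^B_{e_j}+\frac12\mathrm{div}\,e_j\Big)\pm\frac14*\sum e^j\wedge de^j,
\]
with a universal sign. Let $x$ be a coordinate on the ball, let $n_1,n_2$ be an orthonormal frame of $\ker dx$, and let $\phi_1$ be supported in the ball. Consider the symmetric endomorphism
\[
H=\lambda^{-1/2}\phi_1\big(\cos\lambda x\,(n_1\otimes n_1-n_2\otimes n_2)\pm\sin\lambda x\,(n_1\otimes n_2+n_2\otimes n_1)\big),
\]
and let $g_\lambda$ be the metric for which the frame $(1+H)e_j$ is orthonormal.

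The divergences change by $O(\lambda^{-1/2})$, because $dx\circ H=0$ and $\det(1+H)=1-\phi_1^2/\lambda$. In $*\sum e^j\wedge de^j$, the term of order $\lambda^{1/2}$ vanishes because $H$ is symmetric. The quadratic term is $\pm2\phi_1^2|dx|$, with a sign that changes with the one in $H$, and the rest is $O(\lambda^{-1/2})$. Choosing $\phi_1$ and the sign suitably, we get
\[
D_B^{g_\lambda}\psi=(D_B\pm\phi^2)\psi+O(\lambda^{-1/2})\big(|\nabla_B\psi|+|\psi|\big).
\]
The curvature equation changes by $O(\lambda^{-1/2})t^2|\psi|^2$. By (\ref{weitz}) for $g$, the solutions of (\ref{sw}) for $(g_\lambda,m\mp\phi^2)$ with $\|\psi\|=1$ are uniformly bounded, as in Lemma \ref{open}. They would converge to a solution for $(g,m)$, so there are none when $\lambda$ is large. After finitely many steps $m=0$, and the metric is minimal for every $E\in\mathcal S$.
\end{proof}

\begin{remark}
The metrics come from successive compactness arguments, and we have no control on their curvature. In particular, the theorem says nothing about whether the hyperbolic metric of a hyperbolic $L$-space is minimal, which is the question addressed by the spectral criterion of \cite{Lin1} and \cite{LL}.
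\end{remark}

\vspace{0.3cm}
\begin{thebibliography}{KMOS}

\bibitem[Ada]{Ada} D. R. Adams, \textit{A note on Riesz potentials}, Duke Math. J. 42 (1975).

\bibitem[ADH]{ADH} B. Ammann, M. Dahl and E. Humbert, \textit{Surgery and harmonic spinors}, Adv. Math. 220 (2009).

\bibitem[B\"ar]{Bar} C. B\"ar, \textit{Metrics with harmonic spinors}, Geom. Funct. Anal. 6 (1996).

\bibitem[BH]{BH} D. Baraglia and P. Hekmati, \textit{Floer homotopy type and eta invariants of Seifert $3$-manifolds fibering over $\mathbb{RP}^2$}, arXiv:2604.19195.

\bibitem[BGW]{BGW} S. Boyer, C. McA. Gordon and L. Watson, \textit{On L-spaces and left-orderable fundamental groups}, Math. Ann. 356 (2013).

\bibitem[CS]{CS} M. Camar-Eddine and P. Seppecher, \textit{Closure of the set of diffusion functionals with respect to the Mosco-convergence}, Math. Models Methods Appl. Sci. 12 (2002).

\bibitem[CF]{CF} F. Chiarenza and M. Frasca, \textit{A remark on a paper by C. Fefferman}, Proc. Amer. Math. Soc. 108 (1990).

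\bibitem[DLV]{DLV} R. J. Downes, M. Levitin and D. Vassiliev, \textit{Spectral asymmetry of the massless Dirac operator on a 3-torus}, J. Math. Phys. 54 (2013).

\bibitem[Fri]{Fri} T. Friedrich, \textit{Der erste Eigenwert des Dirac-Operators einer kompakten Riemannschen Mannigfaltigkeit nichtnegativer Skalarkr\"ummung}, Math. Nachr. 97 (1980).

\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, \textit{Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem[KMOS]{KMOS} P. Kronheimer, T. Mrowka, P. Ozsv\'ath and Z. Szab\'o, \textit{Monopoles and lens space surgeries}, Ann. of Math. 165 (2007).

\bibitem[LM]{LM} T. Lidman and C. Manolescu, \textit{The equivalence of two Seiberg-Witten Floer homologies}, Ast\'erisque 399 (2018).

\bibitem[Lin1]{Lin1} F. Lin, \textit{Monopole Floer homology and the spectral geometry of three-manifolds}, Comm. Anal. Geom. 28 (2020).

\bibitem[Lin2]{Lin2} F. Lin, \textit{Monopole Floer homology and SOLV geometry}, Ann. H. Lebesgue 3 (2020).

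\bibitem[LL]{LL} F. Lin and M. Lipnowski, \textit{The Seiberg-Witten equations and the length spectrum of hyperbolic three-manifolds}, J. Amer. Math. Soc. 35 (2022).

\bibitem[Man]{Man} C. Manolescu, \textit{Seiberg-Witten-Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. 7 (2003); errata in arXiv:math/0104024.

\bibitem[Mil]{Mil} J. Milnor, \textit{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966).

\bibitem[MOY]{MOY} T. Mrowka, P. Ozsv\'ath and B. Yu, \textit{Seiberg-Witten monopoles on Seifert fibered spaces}, Comm. Anal. Geom. 5 (1997).

\bibitem[Ols]{Ols} P. A. Olsen, \textit{Fractional integration, Morrey spaces and a Schr\"odinger equation}, Comm. Partial Differential Equations 20 (1995).

\bibitem[OS1]{OS1} P. Ozsv\'ath and Z. Szab\'o, \textit{On knot Floer homology and lens space surgeries}, Topology 44 (2005).

\bibitem[OS2]{OS2} P. Ozsv\'ath and Z. Szab\'o, \textit{On the Heegaard Floer homology of branched double-covers}, Adv. Math. 194 (2005).

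\bibitem[Sch]{Sch} G. W. Schwarz, \textit{Smooth functions invariant under the action of a compact Lie group}, Topology 14 (1975).

\end{thebibliography}

\end{document}
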